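\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mmse}{\mathsf{mmse}}

\title{Exact TAP equations for extensive-rank symmetric matrix factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Bayesian estimation of an $N\times M$ matrix $X$ with i.i.d.\ entries from a noisy observation of $XX^\top$ and an arbitrarily weak entrywise view of $X$, when $M/N\to\alpha\in(0,\infty)$. The classical mean-field equations for this problem are not exact, and their corrections have been available only as the first terms of a non-rigorous expansion. We find exact Thouless--Anderson--Palmer (TAP) equations in closed form. We prove that the posterior means satisfy them for every $\alpha$ and every bounded or Gaussian prior, at all signal strengths away from first-order transitions. The Onsager correction is an explicit $N\times N$ matrix. For a Gaussian prior and $\alpha>1$, the equations are solved by a concave program, which gives Bayes optimal factorization in polynomial time.
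\end{abstract}

\section{Introduction}

Much of the theory of low-rank matrix estimation can be read from its TAP equations. These closed equations for the posterior mean identify an effective scalar channel for each coordinate, and their iteration leads to Approximate Message Passing (AMP).

Dictionary learning and covariance estimation call for a rank proportional to the dimension. Mean-field equations and message passing algorithms for this regime were proposed in \cite{SK,KKMSZ,PSC}. Maillard, Krzakala, M\'ezard and Zdeborov\'a \cite{MKMZ} argued that these equations are the second-order truncation of a Plefka--Georges--Yedidia expansion whose higher orders do not vanish. They computed the third order for the symmetric model, and left open the problem of finding the exact equations.

We solve this problem for the symmetric model with Gaussian noise. Our cavity argument resembles the treatment of multi-view networks by Yang, Lin and Sen \cite{YLS}. There, each node carries a vector of labels, and a weak additional view decorrelates the posterior. A cavity computation then shows that a new node sees the rest of the system through a Gaussian channel. The vector has fixed length in \cite{YLS}. In our model its length is proportional to the number of nodes, so that the channel seen by one node is itself a high-dimensional inference problem. Our contributions are the following.
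\begin{itemize}
\item[(i)] We prove closed-form TAP equations for the posterior means of $X$ and $XX^\top$, with no high-temperature or small-rank assumption.
\item[(ii)] For $\alpha>1$, we deduce that optimal denoising reduces to optimal factorization by convex optimization. For a Gaussian prior, we solve both tasks in polynomial time.
\end{itemize}

\subsection{The model}

Let $P$ be a centered law of unit variance. We assume that $P$ is the law of a bounded variable plus an independent $\mathcal N(0,\sigma^2)$ variable, where $\sigma\ge0$. The Rademacher, sparse Rademacher and Gaussian priors are examples. Let $M/N\to\alpha\in(0,\infty)$, and let $\sqrt N X\in\R^{N\times M}$ have i.i.d.\ entries of law $P$. For $\lambda,\eta>0$, we observe $D=(Y,\widetilde X)$, where
\begin{equation}\label{eq:model}
Y=\sqrt\lambda\,XX^\top+Z,\qquad \widetilde X=\sqrt\eta\,X+W.
\end{equation}
Here $Z$ is symmetric, and the variables $Z_{ij}\sim\mathcal N(0,(1+\delta_{ij})/N)$, $i\le j$, and $W_{i\mu}\sim\mathcal N(0,1/N)$ are independent of each other and of $X$. The second view breaks the symmetries of the first, and $\eta$ may be arbitrarily small. We write $|\cdot|$ for Euclidean and Frobenius norms, and set
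\[
m=\E[X\mid D],\qquad S=\E[XX^\top\mid D],\qquad \Sigma=S-mm^\top .
\]

\noindent\textbf{Effective Scalar Channel:} For $x\sim P$, the posterior mean of $x$ given $b=\gamma x+\sqrt\gamma\,\mathcal N(0,1)$ is $f_\gamma(b)=\Psi_\gamma'(b)$, where $\Psi_\gamma(b)=\log\E e^{bx-\gamma x^2/2}$. Denote its mean squared error by $\mmse_P(\gamma)$. Define scalars $v,\gamma,a$, depending on $N$, by
\begin{equation}\label{eq:scalars}
v=\frac1M\E\Tr\Sigma,\qquad \mmse_P(\gamma)=v,\qquad a=\frac1v-\gamma+\eta .
\end{equation}
Discarding $Y$, or revealing all entries of $X$ but one, shows that $\eta\le\gamma\le\lambda+\eta+o(1)$. Comparison with the linear estimator gives $a\ge1+\eta$.

\subsection{Main Results}

Let $\mathsf E_N(s)$ be the value of $N^{-1}\E(|XX^\top-S|^2+|X-m|^2)$ at the parameters $(s\lambda,s\eta)$. It is bounded and non-increasing in $s$. We call $(\lambda,\eta)$ \emph{regular} if the error has no jump there:
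\[
\lim_{\epsilon\downarrow0}\limsup_{N\to\infty}\,[\mathsf E_N(1-\epsilon)-\mathsf E_N(1+\epsilon)]=0 .
\]

\begin{Theorem}\label{thm:main}
Define
\begin{gather*}
K=Y-\sqrt\lambda\,(\Sigma+mm^\top),\qquad C=I+\lambda\Sigma+\frac\lambda a\,mm^\top,\\
H=\sqrt\eta\,\widetilde X+\sqrt\lambda\,Km-\frac\lambda a\,C^{-1}m+(\gamma-\eta)m .
\end{gather*}
\begin{itemize}
\item[(i)] If $(\lambda,\eta)$ is regular, then, with $f_\gamma$ applied entrywise,
\begin{align}
\frac1N\E\Big|m-\frac1{\sqrt N}f_\gamma\big(\sqrt N H\big)\Big|^2&\longrightarrow0,\label{eq:T1}\\
\frac1N\E\Big|\big(aI-\sqrt\lambda\,K+\lambda C^{-1}\big)\Sigma-\alpha I\Big|^2&\longrightarrow0.\label{eq:T2}
\end{align}
\item[(ii)] Without any regularity assumption, both left-hand sides tend to zero in $L^1_{\rm loc}((0,\infty)^2)$ as functions of $(\lambda,\eta)$.
\end{itemize}
\end{Theorem}

The matrices in these equations have squared norms of order $N$, so the errors are negligible relative to the terms. For given $(\gamma,a)$, the equations are the stationarity conditions of the TAP free energy
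\begin{align*}
\mathcal F(m,\Sigma)={}&\frac\alpha2\log\det\Sigma-\frac12\log\det C-\frac14|K|^2-\frac a2\Tr\Sigma\\
&+\frac{\gamma-\eta}2|m|^2+\sqrt\eta\,\langle\widetilde X,m\rangle-\frac1N\sum_{i,\mu}\Psi^*_\gamma(\sqrt N m_{i\mu}),
\end{align*}
where $\Psi_\gamma^*$ is the Legendre transform of $\Psi_\gamma$.

\begin{Corollary}\label{cor:alg}
Let $\alpha>1$ and let $(\lambda,\eta)$ be regular. Restrict $\mathcal F$ to the pairs with $\Sigma\succ0$ and $S=\Sigma+mm^\top\preceq(3+\sqrt\alpha)^2I$.
\begin{itemize}
\item[(i)] For every $P$, $\mathcal F$ is strongly concave in $\Sigma$. If $m$ is fixed at $\E[X\mid D]$, the maximizing $S$ is within $o_{\mathbb P}(\sqrt N)$ of $\E[XX^\top\mid D]$.
\item[(ii)] For $P=\mathcal N(0,1)$, we have $a=1+\eta$, and $\mathcal F$ depends on $\gamma$ only through an additive constant. It is strongly concave in $(m,S)$, and its maximizer is within $o_{\mathbb P}(\sqrt N)$ of $(\E[X\mid D],\E[XX^\top\mid D])$.
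\end{itemize}
\end{Corollary}

\begin{Remark}
Outside the setting of Corollary~\ref{cor:alg}(ii), we do not claim that the equations have a unique solution, or that the relevant solution can be found efficiently. A hard phase is expected for discrete priors \cite{BCKO}. We also do not study the convergence of the expansion in \cite{MKMZ}, or the asymmetric models and non-Gaussian channels considered there.
\end{Remark}

\subsection{Related Literature}

\paragraph{Finite and slowly growing rank:} The cavity analysis in \cite{YLS} builds on \cite{LM} and on the perturbation technique of \cite{Mon}. Barbier, Ko and Rahman \cite{BKR} extend the cavity method to $M=o(\sqrt{\log N})$.

\paragraph{Extensive rank:} For a Gaussian prior and $\eta=0$, the model is rotationally invariant. In that case $m=0$, and $S$ is given by the spectral estimator of \cite{BABP}; see \cite{MKMZ,PBM}. For other priors, \cite{Sem} studies polynomial estimators of small degree, and \cite{BCKO} proposes a phase diagram based on simulations and mean-field arguments. The closest work to ours is \cite{MKMZ}. To our knowledge, exact equations with $m\neq0$ had not been obtained in closed form, even heuristically.

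\paragraph{Techniques:} The equations of Section~\ref{sec:linear} are the adaptive TAP equations of \cite{OW}. For rotationally invariant designs at high temperature, they are proved in \cite{LFSW}; the design that arises here need not be rotationally invariant. We select well-behaved parameters at contact points, following \cite{Mou}. The bound \eqref{eq:wass} is a form of the Wasserstein continuity of entropy \cite{PW}. Lemma~\ref{lem:proj} is in the tradition of central limit theorems for typical projections \cite{DF}, and Section~\ref{sec:row} uses Stein kernels \cite{NP} and Hoeffding's decomposition.

\section{Implications for Representative Models}\label{sec:impl}

\subsection{Two classical cases}
The following consistency checks are not used in the proofs.

\paragraph{Low rank.} Formally let $\alpha\to0$, so that $\Sigma=0$, $m^\top m=(1-v)I$ and $\gamma-\eta=\lambda(1-v)$. Then $H=\sqrt\eta\widetilde X+\sqrt\lambda Ym-\lambda vm$. This is the usual AMP field with its scalar Onsager term.

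\paragraph{Rotational invariance.} Take a Gaussian prior and $\eta=0$, so that $m=0$ and $a=1$. The limiting Cauchy transform $g$ of $Y$ satisfies $y=g^{-1}+g+\alpha\sqrt\lambda/(1-\sqrt\lambda g)$. The estimator of \cite{BABP} maps an eigenvalue $y$ to $\Sigma=(y-2\operatorname{Re}g)/\sqrt\lambda$, so $K=2\operatorname{Re}g$. Taking real and imaginary parts in the bulk gives $|g|^2=C^{-1}$ and $|1-\sqrt\lambda g|^2\Sigma=\alpha$. This is \eqref{eq:T2}.

\subsection{Overcomplete factorization}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
For $T_0\succeq0$, the function $T\mapsto\log\det T-\log\det(T+T_0)$ is concave on $T\succ0$. Indeed, its second derivative in the direction $\Delta$ is $\Tr[((T+T_0)^{-1}\Delta)^2]-\Tr[(T^{-1}\Delta)^2]\le0$. Up to a constant, the two determinants in $\mathcal F$ contribute $\frac\alpha2\log\det T-\frac12\log\det(T+T_0)$, where
\[
\text{(i)}\quad T=\Sigma,\ \ T_0=\frac I\lambda+\frac{mm^\top}a;\qquad
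\text{(ii)}\quad T=\begin{pmatrix}S&m\\m^\top&I\end{pmatrix},\ \ T_0=\begin{pmatrix}I/\lambda&0\\0&I/\eta\end{pmatrix}.
\]
The other terms are concave. In case (ii) they equal $-\frac14|K|^2-\frac a2\Tr S+\sqrt\eta\langle\widetilde X,m\rangle$ plus a constant. Since $\alpha>1$ and $T$ is bounded on the convex feasible set, $\mathcal F$ is strongly concave, uniformly in $N$.

With probability tending to one, $aI-\sqrt\lambda K+\lambda C^{-1}$ has operator norm at most a constant $c$ at the posterior means. By \eqref{eq:T2}, only $o_{\mathbb P}(N)$ eigenvalues of $\Sigma$ lie below $\min(1,\alpha/(2c))$. Raise them to this value. This moves $\Sigma$ by $o_{\mathbb P}(\sqrt N)$, and the new point is feasible with probability tending to one. By Theorem~\ref{thm:main}, the relevant gradient of $\mathcal F$ at this point is $o_{\mathbb P}(\sqrt N)$. Strong concavity completes the proof.
\end{proof}

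\noindent\textbf{Organization:} Section~\ref{sec:stab} shows that posterior means are stable at regular points. Section~\ref{sec:linear} proves TAP equations for linear models with a stable design. Section~\ref{sec:row} reduces one row of \eqref{eq:model} to such a model, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\medskip
\noindent\textbf{Notation:} We write $\|\cdot\|$ for the operator norm, $\|A\|_2=(\E|A|^2)^{1/2}$, and $\odot$ for the entrywise product. For random vectors or matrices,
\[
A\approx B\quad\text{means}\quad \E|A-B|^2=o(N).
\]
Constants $c$ do not depend on $N$. The symbol $o_\epsilon(1)$ denotes a quantity that vanishes when $N\to\infty$ and then $\epsilon\to0$. A matrix is \emph{bounded} if its operator norm is at most $c$. Standard estimates give $\|X\|,\|W\|\le2+\sqrt\alpha$ and $\|Z\|\le3$ outside an event of exponentially small probability. By Markov's inequality, conditional moments of these norms are also bounded outside such an event. These events contribute $o(1)$ to our estimates, so we treat the matrices concerned as bounded.

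In Sections~\ref{sec:linear} and \ref{sec:row} we assume $\sigma>0$. Then $P$ is a Lipschitz image of a standard Gaussian \cite{MS}, so its products satisfy a dimension-free Poincar\'e inequality. Moreover, $\rho=-(\log \frac{dP}{dx})'$ is Lipschitz, and $f_\gamma$ is a bi-Lipschitz bijection of $\R$.

\section{Stability of Posterior Means}\label{sec:stab}

A \emph{channel} at scale $n\in\{N,N^2\}$ consists of a design $O$, a signal $\Phi$ and a standard Gaussian vector $G$ independent of $(O,\Phi)$, with $\dim\Phi+\E|\Phi|^2\le cn$. Put $D_s=(O,\sqrt s\Phi+G)$, $\hat\Phi=\E[\Phi\mid D_1]$, and
\[
F(s)=\frac1nI(\Phi;D_s\mid O),\qquad e(s)=\frac1n\E|\Phi-\E[\Phi\mid D_s]|^2,\qquad \omega_\epsilon=e(1-\epsilon)-e(1+\epsilon).
\]
We use the identities $F'=e/2$ and $-ne'(s)=\E|\Cov(\Phi\mid D_s)|^2$ \cite{GSV,PP}. The channel is \emph{regular} if $\omega_\epsilon=o_\epsilon(1)$. Model \eqref{eq:model} is a channel at scale $N^2$ with $\Phi=\sqrt N(\sqrt{\lambda/2}\,XX^\top,\sqrt\eta X)$, and the two notions of regularity agree.

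Consider a second channel $(O,\Phi^*,G^*)$. Differentiating the output entropy along the segment from $\Phi$ to $\Phi^*$, and applying Cauchy--Schwarz, gives
\begin{equation}\label{eq:wass}
\theta:=\sup_{s\le2}|F(s)-F^*(s)|\le c\|\Phi-\Phi^*\|_2/\sqrt n .
\end{equation}
Since $F$ and $F^*$ are concave,
\begin{equation}\label{eq:compare}
e^*(1-\epsilon)\le e(1-2\epsilon)+4\theta/\epsilon,\qquad e^*(1+\epsilon)\ge e(1+2\epsilon)-4\theta/\epsilon .
\end{equation}
In particular, regularity passes from one channel to the other whenever $\theta\to0$.

\begin{Lemma}\label{lem:contact}
For every channel and every small $\epsilon>0$, there are $s_N\in[1-\epsilon,1+\epsilon]$ such that the channel with signal $\sqrt{s_N}\Phi$ is regular and $\E|\Cov(\Phi\mid D_{s_N})|^2=O(n)$.
\end{Lemma}
\begin{proof}
Let $s_N$ minimize $F(s)+L(s-1)^2$ on $[1/2,2]$. For a large constant $L$ we have $|s_N-1|\le\epsilon$. Minimality gives $2F(s_N)-F(s_N+t)-F(s_N-t)\le2Lt^2$ for small $t$. Together with concavity, this proves both claims.
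\end{proof}

\begin{Lemma}\label{lem:stab}
Fix a regular channel and $\delta>0$. There is $\kappa>0$, depending only on $\delta$, $c$ and the modulus of regularity, such that the following hold for large $N$.
\begin{itemize}
\item[(i)] If $I(\Phi;U\mid D_1)\le\kappa n$, then $\E|\E[\Phi\mid D_1,U]-\hat\Phi|^2\le\delta n$.
\item[(ii)] If a channel $(O,\Phi^*,G^*)$ is coupled to it with $\E|\Phi-\Phi^*|^2+\E|G-G^*|^2\le\kappa n$, then $\E|\hat\Phi-\hat\Phi^*|^2\le\delta n$.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) Let $\tilde\Phi=\E[\Phi\mid D_1,U]$, and let $D^\circ$ be a fresh observation of $\Phi$ at signal-to-noise ratio $\epsilon$. Then
\[
\frac{\epsilon n}2e(1+\epsilon)\le I(\Phi;D^\circ\mid D_1)\le I(\Phi;U\mid D_1)+\frac\epsilon2\E|\Phi-\tilde\Phi|^2 .
\]
By Pythagoras,
\begin{equation}\label{eq:gain}
\E|\tilde\Phi-\hat\Phi|^2\le n\omega_\epsilon+2I(\Phi;U\mid D_1)/\epsilon .
\end{equation}

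(ii) Take $U=\Phi^*+G^*+\sqrt\epsilon\,G^\circ$, with $G^\circ$ fresh. Given $D_1$, this is a noisy observation of $\Phi^*+G^*-\Phi-G$. Hence $I(\Phi;U\mid D_1)\le\kappa n/\epsilon$, and \eqref{eq:gain} controls $\tilde\Phi-\hat\Phi$. Put $u=\E[\Phi^*\mid O,U]$. Since $U$ is a degraded version of $D_1^*$, we have $\E|u-\hat\Phi^*|^2\le n\omega^*_\epsilon$. Finally,
\[
\E|u-\tilde\Phi|^2=\E|\Phi-u|^2-\E|\Phi-\tilde\Phi|^2\le n\big[e^*(1-\epsilon)+c\sqrt\kappa-e(1+\epsilon)+2\kappa/\epsilon^2\big].
\]
With \eqref{eq:compare}, these bounds give $\E|\hat\Phi-\hat\Phi^*|^2\le cn(\omega_{2\epsilon}+\sqrt\kappa/\epsilon^2)$. Choose $\epsilon$ and then $\kappa$.
\end{proof}

\begin{Definition}
Let $T(g)$ be a continuous function of a random vector $g$, with values in a Euclidean space and $\E|T|^4\le cN^2$. It is \emph{stable at scale $n$} if, for every $\delta>0$, there is $\kappa>0$ such that the following holds for large $N$: every coupling of two copies $g,g^*$ with $\E|g-g^*|^2\le\kappa n$ satisfies $\E|T(g)-T(g^*)|^2\le\delta N$. Both $T$ and the law of $g$ may depend on a design shared by the two copies.
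\end{Definition}

\begin{Lemma}\label{lem:lip}
If $T$ is stable at scale $n$ and $\delta>0$, there is a $c_\delta\sqrt{N/n}$-Lipschitz function $\tilde T$ of $g$, possibly depending on the design, with $|\tilde T|\le c_\delta\sqrt N$ and $\E|T-\tilde T|^2\le\delta N$ for large $N$.
\end{Lemma}
\begin{proof}
After projecting onto a large ball, we may assume $|T|\le c\sqrt N$. Given $\epsilon>0$, let $\kappa$ correspond to $\epsilon^2$ in the definition of stability. Consider the closed set
\[
\mathcal E=\{(g,g^*):|g-g^*|^2\le\kappa n,\ |T(g)-T(g^*)|^2\ge\epsilon N\}.
\]
Every coupling gives $\mathcal E$ mass at most $\epsilon$. To see this, restrict the coupling to $\mathcal E$, symmetrize it, complete it on the diagonal, and apply stability. By Strassen's duality \cite{Kel}, the largest mass of $\mathcal E$ under a coupling is the infimum of $\mathbb P(B_1)+\mathbb P(B_2)$ over all covers of $\mathcal E$ by $\{g\in B_1\}\cup\{g^*\in B_2\}$. (We apply this given the design, with measurable selections.) Therefore, for $g,g^*$ outside a set of probability $2\epsilon$,
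\[
|T(g)-T(g^*)|\le\sqrt{\epsilon N}+L|g-g^*|,\qquad L=2c\sqrt{N/(\kappa n)}.
\]
On a maximal $\sqrt{\epsilon N}/L$-separated subset of this good set, $T$ is $2L$-Lipschitz. Extend it by Kirszbraun's theorem, and project onto the ball. The result is within $4\sqrt{\epsilon N}$ of $T$ on the good set. Take $\epsilon$ small.
\end{proof}

\section{TAP Equations for a Linear Model}\label{sec:linear}

In the \emph{linear model with precision $Q$}, a vector $w$ has i.i.d.\ entries of law $P$, independent of $Q$. One observes $Q$ and $b=Qw+Q^{1/2}G$. This is a channel at scale $N$ with signal $Q^{1/2}w$. All precisions below have spectrum in a fixed compact subset of $(0,\infty)$. A smaller precision gives a degraded observation. Hence the model is regular if and only if the minimal squared errors for $w$ at precisions $Q\pm\epsilon I$ differ by $o_\epsilon(1)N$.

Let $g=(g_0;g_1,\dots,g_M)$ be standard Gaussian, where $g_1,\dots,g_M$ have the same dimension $O(N)$. Call an $M\times M$ matrix $B(g)$ \emph{admissible} if it is bounded, stable at scale $N^2$, and equivariant. Equivariance means that permuting $g_1,\dots,g_M$ permutes the rows and columns of $B$ accordingly.

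\begin{Proposition}\label{prop:linear}
Suppose that $Q$ is admissible and its linear model is regular. Put $\hat w=\E[w\mid Q,b]$ and $\Gamma=\E[\Cov(w\mid Q,b)\mid Q]$. Define $v=\E\Tr\Gamma/M$, $\mmse_P(\gamma)=v$ and $a_0=1/v-\gamma$. Then
\[
\hat w\approx f_\gamma(b-Q\hat w+\gamma\hat w),\qquad \Gamma\approx(a_0I+Q)^{-1}.
\]
\end{Proposition}

We will remove one coordinate of $w$. The difficulty is that the remaining minor of $Q$ is correlated with the deleted column. The next two lemmas handle this dependence.

\subsection{Smoothing}
For admissible $B$, let $B^\epsilon(g)=\E[B(g^*)\mid g]$. Here $g_0^*=g_0$ and $g^*_\mu=t_\mu g_\mu+(1-t_\mu^2)^{1/2}g_\mu'$, with $g'$ fresh. The $t_\mu$ are independent, equal to $0$ with probability $\epsilon$ and to $1-\epsilon$ otherwise. Then $B^\epsilon$ is admissible, and stability gives $\E|B^\epsilon-B|^2=o_\epsilon(1)N$. Write $\E_1$ for the expectation over $g_1$, and $g_{-1}$ for the other variables.

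\begin{Lemma}\label{lem:spread}
Fix $\epsilon$ and let $\Delta_B=B^\epsilon-\E_1B^\epsilon$. For every $g_{-1}$ and every $u\perp e_1$,
\[
\E_1|u^\top\Delta_B|^2\le c|u|^2/M,\qquad |u^\top(\E_1B^\epsilon)e_1|^2\le c|u|^2/M .
\]
In particular $\E_1|\Delta_B|^2\le c$. The part of $\Delta_B$ of Hermite degree above $d$ in $g_1$ obeys the first bound with an additional factor $(1-\epsilon)^{2d}$.
\end{Lemma}
\begin{proof}
Let $J=\{1\}\cup\{\mu:t_\mu=0\}$. Condition on $J$ and on the $g_\mu^*$ with $\mu\notin J$. Let $\bar B$ be the conditional mean of $B(g^*)$, and put $B_\nu=\E[B(g^*)\mid g^*_\nu]-\bar B$ for $\nu\in J$. Orthogonality gives $\sum_{\nu\in J}\E|u^\top B_\nu|^2\le c|u|^2$. If $\pi_\nu$ swaps coordinates $1$ and $\nu$, equivariance gives
\begin{align*}
\E|u^\top B_1|^2&=\E|(\pi_\nu u)^\top B_\nu|^2\le2\E|u^\top B_\nu|^2+cu_\nu^2,\\
|u^\top\bar Be_1|^2&=|(\pi_\nu u)^\top\bar Be_\nu|^2\le2|u^\top\bar Be_\nu|^2+cu_\nu^2 .
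\end{align*}
Averaging over $\nu\in J$ bounds both quantities by $c|u|^2/|J|$, and $\E|J|^{-1}\le1/(\epsilon M)$. Now $\E_1B^\epsilon$ is an average of $\bar B$. Likewise, $\Delta_B$ is an average of $B_1$ in which the degree $d$ component is multiplied by $(1-\epsilon)^{d+1}$. Jensen's inequality finishes the proof.
\end{proof}

\subsection{Gaussian projections of the posterior}

\begin{Lemma}\label{lem:proj}
Let $\bar A(g_{-1})$ be the precision of a regular linear model in $\R^{M-1}$, whose posterior covariance $\mathsf C$ satisfies $\E|\mathsf C|^2=O(M)$. Let $\Delta$ consist of two matrices from Lemma~\ref{lem:spread} placed side by side, with the first row deleted. Let $V=\Delta T$, where $T(g)$ has a tight number of columns, each of bounded norm. Suppose that $A^*=\bar A+V\Lambda V^\top$ is a precision, with $\Lambda(g)$ bounded and diagonal.

Then, at precision $A^*$, the posterior law of $V^\top w$ is asymptotically Gaussian with a covariance that depends only on $g$. That is, its L\'evy--Prokhorov distance to such a law tends to zero in probability.
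\end{Lemma}
\begin{proof}
By tightness, we may assume that the number of columns is bounded. Steps 1 and 2 take place at precision $\bar A$. Put $\bar{\mathsf C}=\E[\mathsf C\mid g]\preceq I$ and $\Xi=\mathsf C-\bar{\mathsf C}$. Given $g_{-1}$, the matrix $\Xi$ is independent of $g_1$.

\smallskip\noindent\underline{Step 1.} We show that $V^\top\Xi V\to0$ in probability. First, for every bounded matrix $B(g_{-1})$,
\begin{equation}\label{eq:trace}
\E|\Tr B\Xi|=o(M).
\end{equation}
Indeed, $\Tr B\mathsf C$ is the posterior mean of $w^\top Bw$ minus $\hat w^\top B\hat w$. The first term is $\Tr B+O(\sqrt M)$ in $L^2$. By Lemmas~\ref{lem:stab}(ii) and \ref{lem:lip}, $\hat w$ is approximated by Lipschitz functions of $(w,G)$. So the second term concentrates given $g_{-1}$, by the Poincar\'e inequality.

Fix $g_{-1}$. Let $\zeta$ be a fresh standard Gaussian vector, and let $u$ be the part of $\Delta\zeta$ of degree at most $d$ in $g_1$. Lemma~\ref{lem:spread} gives $\E uu^\top\preceq cI/M$. For an independent copy $u'$ and a unit vector $x$, Gaussian hypercontractivity yields
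\[
\E(u\cdot u')^4+\E(u\cdot x)^4\le c_d/M^2 .
\]
Consider the linear map $\mathcal R:B\mapsto\sqrt M\,u^\top Bu$ from matrices to $L^2(g_1,\zeta)$. The operator $\mathcal R\mathcal R^*$ has kernel $M(u\cdot u')^2$, so its Hilbert--Schmidt norm is at most $c_d$. Its $k$-th eigenvalue is therefore at most $c_d/\sqrt k$. If $h_l$ are its orthonormal eigenfunctions, the matrices $B_l=M\E[h_luu^\top]$ are bounded, by Cauchy--Schwarz. Expanding $u^\top\Xi u$ in the $h_l$ gives
\[
\E|u^\top\Xi u|\le\frac1M\sum_{l\le k}\E|\Tr B_l\Xi|+\Big(\frac{c_d\,\E|\Xi|^2}{M\sqrt k}\Big)^{1/2}.
\]
By \eqref{eq:trace}, this vanishes as $N\to\infty$ and then $k\to\infty$. Since $\bar{\mathsf C}\preceq I$, replacing $u$ by $\Delta\zeta$ costs at most $c(1-\epsilon)^d$. Thus $\E|\zeta^\top\Delta^\top\Xi\Delta\zeta|\to0$. The $L^1$ and $L^2$ norms of Gaussian quadratic forms are equivalent, so $\E|\Delta^\top\Xi\Delta|\to0$. This proves the claim.

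\smallskip\noindent\underline{Step 2.} The posterior cumulant generating function of $V^\top w$ has Hessian $V^\top\mathsf C(b+Vt)V$ at $t$. Given $(g,w)$, the law of $b+Vt$ has bounded $\chi^2$-divergence from that of $b$, locally uniformly in $t$. By Step 1, the Hessian minus $V^\top\bar{\mathsf C}V$ tends to zero in probability. It is bounded in $L^2$, because $\E|V^\top w|^8\le c$, so it tends to zero in $L^1$. Integrating twice in $t$ shows that the posterior law is asymptotically Gaussian with covariance $V^\top\bar{\mathsf C}V$.

\smallskip\noindent\underline{Step 3.} The perturbation $V\Lambda V^\top$ has bounded Frobenius norm. Hence the law of $(g,b)$ at precision $A^*$ has bounded relative entropy with respect to its law at precision $\bar A$. So Step 2 remains valid when $b$ is generated at precision $A^*$.

At a given $b$, the $A^*$-posterior of $x=V^\top w$ is the $\bar A$-posterior tilted by $e^{-x^\top\Lambda x/2}$. Being the true posterior, it is tight, and its moments are bounded in mean. Along any subsequence on which these laws, $\Lambda$ and $V^\top\bar{\mathsf C}V$ converge jointly in distribution, its limit is a normalized quadratic tilt of a Gaussian law. This limit is Gaussian, with covariance determined by the limit of the $g$-measurable pair $(\Lambda,V^\top\bar{\mathsf C}V)$.
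\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}

We may replace $Q$ by $s_NQ^\epsilon$, with $s_N$ from Lemma~\ref{lem:contact}. Indeed, by Lemma~\ref{lem:stab}(ii), this changes $\hat w$ by $o_\epsilon(1)\sqrt N$ in $L^2$. The same then holds for $\Gamma=I-\E[\hat ww^\top\mid g]$, by Bessel's inequality. We continue to write $Q$ for the new precision, and put $\Delta_Q=Q-\E_1Q$.

The same argument, applied to $Q(g)$ and $Q(g^*)$, shows that $\Gamma$ is admissible. By Lemma~\ref{lem:lip}, it is approximated by matrices whose entries have variance $O(1/N)$. By exchangeability,
\begin{equation}\label{eq:diag}
\E|\Gamma_{11}-v|\to0 .
\end{equation}
Let $r(x)=\rho(x)-a_0x$. Integration by parts under the posterior gives
\begin{equation}\label{eq:defect}
E:=\E[\Cov(r(w),w\mid Q,b)\mid Q]=I-(a_0I+Q)\Gamma .
\end{equation}
This matrix is admissible, so it is approximated by its smoothed versions $B=E^{\epsilon'}$. Let $\hat r$ be the posterior mean of $r(w_1)$. To prove $E\approx0$, it suffices to show, for each such $B$, that
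\begin{equation}\label{eq:goal}
M^{-1}\E\langle B,E\rangle=\E[(r(w_1)-\hat r)(Bw)_1]\to0 .
\end{equation}

\noindent\underline{Step 1: removing a coordinate.} Write $w=(w_1,w')$ and $Q=\left(\begin{smallmatrix}q_0&q^\top\\q&Q'\end{smallmatrix}\right)$. Observing $b$ is equivalent to observing
\[
b_1=q_0w_1+q\cdot w'+\sqrt{q_0}\,z_1
\]
together with a linear model for $w'$ with precision $A=Q'-qq^\top/q_0$. The latter is independent of $w_1$ and of the standard Gaussian $z_1$. Let $p$ be the first row of $B$ without its first entry.

Fix a small $\delta>0$. Let $V$ have the following columns, each with its first entry deleted: $\Delta_Qe_1$, $(B-\E_1B)^\top e_1$, and the unit eigenvectors of $\Delta_Q$ whose eigenvalues exceed $\delta$ in modulus. By Lemma~\ref{lem:spread}, $V$ has the form required in Lemma~\ref{lem:proj}, and its first two columns are within $O(M^{-1/2})$ of $q$ and $p$. For a bounded diagonal $\Lambda$ and large $N$,
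\[
\|A-\E_1Q'-V\Lambda V^\top\|\le2\delta .
\]
The proof of Lemma~\ref{lem:contact} applies equally to an additive shift of the precision. It gives deterministic $c_\pm\in[2\delta,3\delta]$ such that $\E_1Q'\pm c_\pm I$ satisfy the hypotheses on $\bar A$ in Lemma~\ref{lem:proj}. Put $A^\pm=\E_1Q'\pm c_\pm I+V\Lambda V^\top$. Then
\[
A-5\delta I\preceq A^-\preceq A\preceq A^+\preceq A+5\delta I .
\]

\noindent\underline{Step 2: solving the two modified models.} Keep $b_1$ and replace $A$ by $A^\pm$. By Lemma~\ref{lem:proj}, given the observation of $w'$, the pair $(q\cdot w',p\cdot w')$ is asymptotically Gaussian with $g$-measurable covariance. Subtract the conditional mean of $q\cdot w'$ from $b_1$. What remains is $q_0w_1+\nu$, where $\nu$ is asymptotically a centered Gaussian. Denote its $g$-measurable variance by $q_0^2/\gamma^\pm$.

The noise $z_1$ makes the likelihood of $b_1$ bounded and continuous. Posterior means may therefore be computed in the limiting Gaussian model, with $o(1)$ error in $L^2$. In that model, $\beta=\gamma^\pm(w_1+\nu/q_0)$ is the output of the scalar channel. The regression of $\sqrt{q_0}z_1$ on $\nu$ is $\beta-\gamma^\pm w_1$, and the regression of $p\cdot w'$ on $\nu$ has a bounded $g$-measurable slope. Also, the posterior covariance of $\rho(w_1)$ and $w_1$ has mean $1-\gamma^\pm\mmse_P(\gamma^\pm)$. Consequently
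\begin{align}
\hat w_1^\pm&=f_{\gamma^\pm}\big(\sqrt{q_0}\,\hat z_1^\pm+\gamma^\pm\hat w_1^\pm\big)+o(1),\label{eq:pm1}\\
\big|\E[(r(w_1)-\hat r^\pm)(Bw)_1]\big|&\le c\,\E\big|1-(\gamma^\pm+a_0)\mmse_P(\gamma^\pm)\big|+o(1).\label{eq:pm2}
\end{align}

\noindent\underline{Step 3: returning to $A$.} Up to $o(1)$, we have $\mmse_P(\gamma^+)\le\Gamma_{11}\le\mmse_P(\gamma^-)$. The modified models lie between the precisions $Q\pm5\delta I$. By regularity and exchangeability, the expected gap between the two bounds is $o_\delta(1)$. With \eqref{eq:diag}, this gives $\E|\gamma^\pm-\gamma|=o_\delta(1)$.

Couple the three observations so that they are successive degradations. For each of $w_1$, $z_1$ and $r(w_1)$, the squared $L^2$ distance between the posterior means at $A$ and $A^+$ is at most the difference of the errors at $A^-$ and $A^+$. These errors are continuous functions of $(q_0,\gamma^\pm)$ up to $o(1)$, so the distance is $o_\delta(1)$. Now let $\delta\to0$. Since $\sqrt{q_0}\hat z_1=(b-Q\hat w)_1$, equation \eqref{eq:pm1} gives the first assertion. Since $(\gamma+a_0)v=1$, equation \eqref{eq:pm2} gives \eqref{eq:goal}, and hence the second assertion. \qed

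\section{Cavity Computation for One Row}\label{sec:row}

In this section, the diagonal of $Y$ is not observed and the model is regular. The parameters $(\lambda,\eta)$ may vary with $N$ in a compact subset of $(0,\infty)^2$.

Remove one row of $X$ and denote it by $w^\top/\sqrt N$. Let $X'$ be the remaining rows and $D'$ the observations that involve only them. Define $m',\Sigma'$ from $(X',D')$, and put $\xi=X'-m'$. Besides $D'$, the data consist of
\begin{equation}\label{eq:row}
y=\sqrt\lambda X'w+z=\sqrt\lambda\,m'w+u,\qquad \tilde y=\sqrt\eta\,w+\tilde z,\qquad\text{where }u=\sqrt\lambda\,\xi w+z,
\end{equation}
and $z,\tilde z$ are standard Gaussian. Removing a row changes the mutual information by $O(N)$. By \eqref{eq:compare}, the system $(X',D')$ is regular.

\begin{Lemma}\label{lem:avg}
Let $U$ be generated from $(X',D')$ and fresh randomness, with $I(X';U\mid D')=o(N^2)$.
\begin{itemize}
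\item[(i)] $\E[\xi\mid D',U]\approx0$ and $\E[\xi\xi^\top\mid D',U]\approx\Sigma'$.
\item[(ii)] Suppose that $U$ contains a fresh vector $\varepsilon\in\R^M$ with i.i.d.\ centered bounded entries. For every bounded $D'$-measurable $B$, we have $\E[\xi B\diag(\varepsilon)\xi^\top\mid D',U]\approx0$.
\end{itemize}
\end{Lemma}
\begin{proof}
Part (i) follows from Lemma~\ref{lem:stab}(i), since the diagonal of $X'X'^\top$ has total variance $O(1)$.

For (ii), fix $k$ and take conditionally independent copies $U^1,\dots,U^k$, containing $\varepsilon^1,\dots,\varepsilon^k$. Let $\mathcal G$ be generated by $D'$, these copies, and a fresh Gaussian observation of $\sqrt NX'$ at signal-to-noise ratio $s$. Since $\int_0^\infty\E|\Cov(\sqrt NX'\mid\mathcal G)|^2ds\le NM$, some $s\le k^{-1/2}$ satisfies $\E|\Cov(X'\mid\mathcal G)|^2\le c\sqrt k$. By Lemma~\ref{lem:stab}(i), $\bar\xi=\E[\xi\mid\mathcal G]$ has $\E|\bar\xi|^2=o_{1/k}(1)N$. With $C_\mu=\Cov(\xi Be_\mu,\xi e_\mu\mid\mathcal G)$,
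\[
\E[\xi B\diag(\varepsilon^t)\xi^\top\mid\mathcal G]=\bar\xi B\diag(\varepsilon^t)\bar\xi^\top+\sum_\mu\varepsilon^t_\mu C_\mu .
\]
Outside an exponentially unlikely event, the matrix $(\varepsilon^t_\mu)$ has norm at most $c\sqrt M$, with $c$ independent of $k$. Therefore
\[
\frac1k\sum_{t\le k}\E\Big|\sum_\mu\varepsilon^t_\mu C_\mu\Big|^2\le\frac{cM}k\,\E|\Cov(X'\mid\mathcal G)|^2+o(1)\le\frac{cN}{\sqrt k}.
\]
Apply Jensen's inequality to pass from $\mathcal G$ to $(D',U^t)$, and let $k\to\infty$.
\end{proof}

\subsection{A Gaussian surrogate}

We need to treat a few partial rows at once. For $l=1,2,3$, let $w^l$ be independent copies of $w$. Let $\chi^l\in\{0,1\}^M$ be fresh masks, with $(\chi^l_\mu)_l$ i.i.d.\ over $\mu$ and $\E\chi^l_\mu=p_l$. For constants $\sigma_l>0$ and fresh standard Gaussians $z^l$, put
\[
u^l=\sqrt\lambda\,\xi(\chi^l\odot w^l)+\sigma_lz^l .
\]

\begin{Lemma}\label{lem:stein}
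Let $h$ be a vector-valued function of $D'$, of $(\chi^l,w^l,u^l)_l$ and of independent auxiliary variables. Let $\nabla h$ be its derivative in $(w^l,u^l)_l$. Then
\[
\E[h\cdot u^l]=\E\langle\sigma_l^2I+\lambda p_l\Sigma',\partial_{u^l}h\rangle+o(\sqrt N)\|\nabla h\|_2 .
\]
If $\varphi$ is Lipschitz and orthogonal to $1$ and $x$ in $L^2(P)$, and $B$ is bounded and $D'$-measurable, then $\E[h\cdot\xi B(\chi^l\odot\varphi(w^l))]=o(\sqrt N)\|\nabla h\|_2$.
\end{Lemma}
\begin{proof}
A centered Lipschitz $\varphi$ has a Stein kernel $\tau$, meaning that $\E[\varphi\,\phi]=\E[\tau\phi']$ under $P$ for all smooth $\phi$. It is bounded because $P$ is a Lipschitz image of a Gaussian \cite{NP}, and $\E\tau=\E[x\varphi(x)]$. Put $\Lambda=\diag(\chi^l\odot\tau(w^l))$. Integrating by parts in $w^l$ given $(X',D')$,
\[
\E[h\cdot\xi B(\chi^l\odot\varphi(w^l))]=\E\langle\xi B\Lambda,\partial_{w^l}h\rangle+\sqrt\lambda\,\E\langle\xi B\Lambda\xi^\top,\partial_{u^l}h\rangle .
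\]
Condition on the arguments of $h$, which carry information $O(N)$ about $X'$ given $D'$. By Lemma~\ref{lem:avg}, the first term is negligible, and $\Lambda$ can be replaced by its mean in the second. This proves the second claim. For the first, take $B=I$ and $\varphi(x)=x$, and also integrate by parts in $z^l$.
\end{proof}

\begin{Proposition}\label{prop:clt}
Given $D'$ and the masks, let $\bar w^l\sim P^{\otimes M}$ and $\bar u^l\sim\mathcal N(0,\sigma_l^2I+\lambda p_l\Sigma')$ all be independent. There is a coupling with $(w^l,u^l)_l\approx(\bar w^l,\bar u^l)_l$.
\end{Proposition}
\begin{proof}
Stack the three vectors, and let $\Omega$ be the covariance of $\bar u$. Let $\phi(w,u)$ be $1$-Lipschitz, and allow it to depend on $D'$ and the masks. Take $\bar u$ conditionally independent of $(X',w,u)$. Set $u_t=\sqrt t\,u+\sqrt{1-t}\,\bar u$ and $h=\E_{\bar u}(\nabla_u\phi)(w,u_t)$. Gaussian integration by parts gives
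\[
\frac d{dt}\E\phi(w,u_t)=\frac1{2\sqrt t}\big(\E[h\cdot u]-\E\langle\Omega,\partial_uh\rangle\big).
\]
Another integration by parts in $\bar u$, followed by Bessel's inequality, gives $|\nabla h|\le c/\sqrt{1-t}$. By Lemma~\ref{lem:stein}, the integral over $t\in[0,1]$ is $o(\sqrt N)$, uniformly in $\phi$. Kantorovich duality provides a coupling at mean distance $o(\sqrt N)$. The distance has fourth moment $O(N^2)$, so its second moment is $o(N)$.
\end{proof}

The \emph{surrogate row} is obtained from \eqref{eq:row} by taking $u\sim\mathcal N(0,I+\lambda\Sigma')$ independent of $(w,\tilde z)$, given $D'$.

\subsection{Nonlinear functions of a row}

The next result is the main input for \eqref{eq:T2}. It says that only the affine part of a statistic of the row contributes to the posterior mean of its product with $\xi$.

\begin{Proposition}\label{prop:nonlin}
Let $\omega=(w,u,\tilde z)$. Let $\psi(\omega)\in\R^M$ be a $D'$-measurable function with Lipschitz constant $O(1)$ and $|\psi|=O(\sqrt N)$. Let $\psi_0$ be its projection onto affine functions under the surrogate law given $D'$. Then
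\[
\|\E[\xi\psi(\omega)\mid D]\|_2\le c\|\psi_0\|_2+o(\sqrt N),
\]
where $c$ does not depend on $\psi$.
\end{Proposition}
\begin{proof}
Let $h$ be a function of $D$ with $\E|h|^2\le N$. We bound $\E[h\cdot\xi\psi]$. Given $D'$, the true and surrogate rows have the same first two moments. So $\psi_0$ contributes at most $c\sqrt N\|\psi_0\|_2$.

Grade functions of the surrogate row by their Hoeffding order in $w$ plus their Hermite degree in $(u,\tilde z)$. Fix $\epsilon>0$. The embedding $H^1(P)\subset L^2(P)$ is compact, as it is for the Gaussian measure. Hence there are orthonormal Lipschitz functions $1,x,\varphi_1,\dots,\varphi_d$ whose span approximates every $\phi$ within $\epsilon\|\phi'\|_2$. Let $B_l=\E[\psi\,\varphi_l(w)^\top\mid D']$ under the surrogate law. These matrices and the linear part of $\psi_0$ are bounded, by the Poincar\'e inequality. Write
\[
\psi=\psi_0+\sum_{l\le d}B_l\varphi_l(w)+\psi_2 .
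\]
Then $\psi_2$ is Lipschitz. Under the surrogate law it is centered, and its degree one part has squared norm at most $\epsilon^2\E|\partial_w\psi|^2=O(\epsilon^2N)$.

\smallskip\noindent\underline{Step 1: entrywise terms.} Split each of $z,\tilde z$ into two independent halves, and let $\tilde h$ be the average of $h$ over the second halves. Bessel's inequality and \eqref{eq:row} give $\|\nabla\tilde h\|_2\le c\sqrt N$. By Lemma~\ref{lem:stein},
\[
\E[h\cdot\xi B_l\varphi_l(w)]=\E[\tilde h\cdot\xi B_l\varphi_l(w)]=o(N).
\]

\noindent\underline{Step 2: splitting the row.} Assign the $M$ coordinates independently and uniformly to $L$ groups, and split each of $z,\tilde z$ into $L$ i.i.d.\ parts. This gives $\omega=\omega_1+\dots+\omega_L$, with independent summands given $\mathcal X=(X',D',\text{groups})$. Let $\psi_2=\sum_{J\subset[L]}\psi_{2,J}$ be the Hoeffding decomposition given $\mathcal X$. If $\omega^*$ is obtained by resampling all summands but $\omega_1$, then
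\[
\E\Big|\sum_{|J|\le1}\psi_{2,J}\Big|^2\le\sum_{l\le L}\E\big|\E[\psi_2\mid\mathcal X,\omega_l]\big|^2=L\,\E[\psi_2(\omega)\cdot\psi_2(\omega^*)].
\]
Apply Proposition~\ref{prop:clt} with masks $\chi,1-\chi,1-\chi$, where $\chi$ indicates the first group, and with $\sigma_l^2=p_l$. Up to $o(N)$, the last expectation can then be computed under the surrogate law. There, the resampling multiplies the component of degree $j$ by $L^{-j}$. Hence the display is $O(\epsilon^2+1/L)N+o(N)$.

\smallskip\noindent\underline{Step 3: components of order at least two.} Given $\mathcal X$, take $k=\lceil\sqrt N\rceil$ independent copies of each $\omega_l$, the first being $\omega_l$ itself. Let $U$ consist of these copies and the groups. Its information about $X'$ is $O(N^{3/2})$, so $\bar\xi=\E[\xi\mid D',U]\approx0$. Since $h$ and $\psi_2$ are functions of $(D',U)$,
\[
\E[h\cdot\xi\psi_2]=\E[h\cdot\bar\xi\psi_2].
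\]
Fix $J$ with $|J|\ge2$. For $t\in[k]^J$, let $x_t$ be $\psi_{2,J}$ evaluated on the copies indexed by $t$. Let $\Theta$ be the average of $x_tx_t^\top$. If $t\ne t'$, then $x_t$ is a centered Lipschitz function of a copy that does not enter $x_{t'}$. The Poincar\'e inequality gives $\E(x_t\cdot x_{t'})^2=O(N)$. Therefore $\E|\Theta|^2=O(N+N^2/k^2)=O(N)$. The matrix $\bar\xi$ is invariant under permutations of the copies of each $\omega_l$, so
\[
\E|\bar\xi\psi_{2,J}|^2=\E\langle\bar\xi^\top\bar\xi,\Theta\rangle\le c\|\bar\xi\|_2\|\Theta\|_2=o(N).
\]
Combine this with Step 2, and let $L\to\infty$ and $\epsilon\to0$.
\end{proof}

\subsection{The row posterior}

\begin{Proposition}\label{prop:row}
Let $\hat w=\E[w\mid D]$ and $C'=I+\lambda\Sigma'+\frac\lambda am'm'^\top$. Put $r(x)=\rho(x)-(a-\eta)x$ and $\psi=r(w)-\E[r(w)\mid D]$.
\begin{itemize}
\item[(i)] $\hat w\approx f_\gamma\big(\sqrt\lambda\,\E[X'^\top z\mid D]+\sqrt\eta\,\tilde y+(\gamma-\eta)\hat w\big)$.
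\item[(ii)] Up to errors of expected trace norm $o(N)$,
\[
\E[\Cov(z\mid D)\mid D']=I-C'^{-1},\qquad \E[\Cov(z,w\mid D)\mid D']=-\tfrac{\sqrt\lambda}aC'^{-1}m' .
\]
\item[(iii)] $\E[X'\psi\mid D]\approx0$ and $\E(\psi\cdot w)^2=o(N^2)$.
\end{itemize}
\end{Proposition}
\begin{proof}
\underline{Step 1: comparison with the surrogate.} Split $z=z_1+z_2$ into independent halves. View \eqref{eq:row} as a channel at scale $N$, with design $D'$, signal $(\sqrt2(\sqrt\lambda X'w+z_1),\sqrt\eta w)$ and noise $(\sqrt2z_2,\tilde z)$. At parameter $s$, its squared error is
\[
\frac{N-1}{1+s}+\frac{2\lambda}{(1+s)^2}\,\mmse_s(X'w)+\eta\,\mmse_s(w).
\]
For $|s-1|\le\epsilon$, this experiment on $(X',w)$ lies between the full models with parameters $(1\pm\epsilon)(\lambda,\eta)$. Since the rows are exchangeable, the channel is regular. By Proposition~\ref{prop:clt}, its signal is within $o(\sqrt N)$ of the surrogate signal. Thus the surrogate channel is regular too. By Lemma~\ref{lem:stab}(ii), the vectors $\hat w$ and $\hat z=\E[z\mid D]=2\E[z_2\mid D]$ agree with their surrogate versions in the sense of $\approx$.

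Put $R=(I+\lambda\Sigma')^{-1}$. The surrogate is the linear model with
\[
Q=\eta I+\lambda m'^\top Rm',\qquad b=\sqrt\lambda\,m'^\top Ry+\sqrt\eta\,\tilde y .
\]
We clip the singular values of $m'$ on the exceptional event to make $Q$ bounded. Changing $s$ to $1\pm\epsilon$ moves the precision by at least $\epsilon\eta I$ in each direction, so this linear model is regular.

Let $g_0$ be the standardized noise in $Y$. Let $g_\mu$ collect the standard Gaussians that generate the $\mu$-th columns of $X'$ and $W$. Then $Q$ is equivariant. By Lemma~\ref{lem:stab}(ii) for $(X',D')$, the matrices $m'$, $\Sigma'$ and $Q$ are stable at scale $N^2$. Proposition~\ref{prop:linear} therefore applies. Its scalars agree with $v$, $\gamma$ and $a-\eta$ up to $o(1)$.

\smallskip\noindent\underline{Step 2: parts (i) and (ii).} Let $h$ be a function of $D$, and let $\tilde h$ be its average over $z_2$. Integration by parts, Bessel's inequality and Lemma~\ref{lem:avg}(i) give
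\[
\E[h\cdot\xi^\top z]=2\E[\tilde h\cdot\xi^\top z_1]=\E\langle\xi^\top,\partial_y\tilde h\rangle=o(\sqrt N)\|h\|_2 .
\]
Hence $\E[X'^\top z\mid D]\approx m'^\top\hat z$. In the surrogate, given $w$ and the data, $z$ has mean $R(y-\sqrt\lambda m'w)$ and covariance $I-R$. Integrating by parts under the true posterior, we obtain
\begin{equation}\label{eq:score}
\E[\rho(w)\mid D]=\sqrt\lambda\,\E[X'^\top z\mid D]+\sqrt\eta\,\tilde y-\eta\hat w\approx b-Q\hat w .
\end{equation}
This proves (i).

The matrices in (ii) are $I-\E[\hat z\hat z^\top\mid D']$ and $-\E[\hat z\hat w^\top\mid D']$. By Step 1, they are within $o(N)$ in expected trace norm of their surrogate values. Those values are $I-R+\lambda Rm'\Gamma m'^\top R$ and $-\sqrt\lambda Rm'\Gamma$. Insert $\Gamma\approx(aI+\lambda m'^\top Rm')^{-1}$ and use the Woodbury identity.

\smallskip\noindent\underline{Step 3: part (iii).} In the surrogate, $b-Q\hat w$ is exactly the posterior mean of $\rho(w)$. By \eqref{eq:score}, $\psi\approx\bar\psi$, where $\bar\psi$ is the surrogate version of $\psi$. This vector is orthogonal to all functions of the surrogate data. By \eqref{eq:defect}, $\E[\bar\psi w^\top\mid D']\approx0$. Since $u$ and $\tilde z$ are bounded linear combinations of $w$ and the data, the affine part of $\bar\psi$ is $\approx0$.

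By Lemmas~\ref{lem:stab}(ii) and \ref{lem:lip}, for each $\delta>0$, $\bar\psi$ is within $\delta\sqrt N$ in $L^2$ of a Lipschitz function of the surrogate row. Evaluated at the true row, this function is within $(\delta+o(1))\sqrt N$ of $\psi$. Proposition~\ref{prop:nonlin}, followed by $\delta\to0$, gives $\E[\xi\psi\mid D]\approx0$. This is the first claim, since $\E[\psi\mid D]=0$.

By the Poincar\'e inequality, the inner product of the Lipschitz function with $w$ concentrates given $D'$. Its conditional mean is $O(\delta N)+o(N)$ in $L^2$. So $\psi\cdot w/N\to0$ in probability, and the second claim follows because this variable has bounded moments.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
\underline{Step 1: reduction.} Fix a small $\epsilon>0$ and make three changes.
\begin{itemize}
\item Replace each $x\sim P$ by $\sqrt{1-\epsilon^2}\,x+\epsilon\,\mathcal N(0,1)$.
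\item Replace the diagonal of $XX^\top$ in the signal by its mean. This makes the diagonal of $Y$ uninformative, and moves $\Phi$ by $O(\sqrt N)$ in $L^2$.
\item Multiply $(\lambda,\eta)$ by the number $s_N$ of Lemma~\ref{lem:contact}.
\end{itemize}
By Lemma~\ref{lem:stab}(ii), $(Y,\widetilde X,m,S)$ moves by $o_\epsilon(1)\sqrt N$ in $L^2$. Hence $(v,\gamma,a)$ moves by $o_\epsilon(1)$. The functions $f_\gamma$ are uniformly Lipschitz, and $f_\gamma(b)$ moves by $o_\epsilon(1)(1+|b|)$. So it suffices to prove \eqref{eq:T1} and \eqref{eq:T2} for the new model. It satisfies the assumptions of Section~\ref{sec:row}, and in addition
\begin{equation}\label{eq:susc}
\E|\Cov(\Phi\mid D)|^2=O(N^2).
\end{equation}
Set the diagonal of $Z$ to zero. Then $K\approx\E[Z\mid D]$. For a random matrix $A$, write $\delta A=A-\E[A\mid D]$, and define the bounded matrices
\[
\mathcal A=\E[\delta Z\,\delta Z\mid D],\qquad \mathcal B=\E[\delta Z\,\delta X\mid D].
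\]

\noindent\underline{Step 2: equations involving $\mathcal A$ and $\mathcal B$.} Sum Proposition~\ref{prop:row}(i) over the rows. Since $\E[ZX\mid D]\approx Km+\mathcal B$,
\begin{equation}\label{eq:pre1}
m\approx N^{-1/2}f_\gamma\Big(\sqrt N\big[\sqrt\eta\,\widetilde X+\sqrt\lambda(Km+\mathcal B)+(\gamma-\eta)m\big]\Big).
\end{equation}
Integration by parts under the posterior gives the exact identity
\[
\E\Big[\big(N^{-1/2}\rho(\sqrt NX)+\eta X-\sqrt\lambda\,ZX\big)\delta X^\top\Bigm|D\Big]=\frac MN I .
\]
Summing Proposition~\ref{prop:row}(iii) over the rows gives
\[
\E[N^{-1/2}\rho(\sqrt NX)\,\delta X^\top\mid D]\approx(a-\eta)\Sigma .
\]
Here its two claims control the off-diagonal and diagonal entries respectively. Next, $\delta(XX^\top)=X\delta X^\top+\delta X\,m^\top-\Sigma$ and $\delta Z\approx-\sqrt\lambda\,\delta(XX^\top)$. Hence
\[
\E[ZX\delta X^\top\mid D]\approx K\Sigma-\mathcal A/\sqrt\lambda-\mathcal Bm^\top .
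\]
Combining the last three displays,
\begin{equation}\label{eq:pre2}
(aI-\sqrt\lambda K)\Sigma+\mathcal A+\sqrt\lambda\,\mathcal Bm^\top\approx\alpha I .
\end{equation}

\noindent\underline{Step 3: identifying $\mathcal A$ and $\mathcal B$.} Let $D'_j$ be the data without row $j$. Call a $D$-measurable matrix $B$ \emph{insensitive} if $B\approx\E[B\mid D_j']$ uniformly in $j$. This property is preserved by $\approx$, by Lipschitz maps, and by products of bounded matrices. The matrices $Y$ and $\widetilde X$ have it, as do $m$ and $S$ by Lemma~\ref{lem:avg}(i). Since $f_\gamma^{-1}$ is Lipschitz, \eqref{eq:pre1} shows that $\mathcal B$ is insensitive. By \eqref{eq:pre2}, so is $\mathcal A$.

Let $z_j=\sqrt NZe_j$ and $w_j=\sqrt NX^\top e_j$. Then
\[
\mathcal A=\frac1N\sum_j\Cov(z_j\mid D),\qquad \mathcal B=\frac1N\sum_j\Cov(z_j,w_j\mid D).
\]
By \eqref{eq:susc} and exchangeability, each of these covariances has $\|\cdot\|_2$-norm $O(\sqrt N)$. Let $B$ be bounded and insensitive. Cauchy--Schwarz allows us to replace $B$ by $\E[B\mid D_j']$ in the $j$-th term of $\E\langle B,\mathcal A\rangle$, at cost $o(N)$. Proposition~\ref{prop:row}(ii) and Lemma~\ref{lem:avg}(i) then give
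\[
\E\langle B,\mathcal A-(I-C^{-1})\rangle=o(N).
\]
The choice $B=\mathcal A-(I-C^{-1})$ is allowed. The same argument applies to $\mathcal B$, and therefore
\[
\mathcal A\approx I-C^{-1},\qquad \mathcal B\approx-\frac{\sqrt\lambda}aC^{-1}m .
\]
Substitution in \eqref{eq:pre1} yields \eqref{eq:T1}. Finally,
\[
\mathcal A+\sqrt\lambda\,\mathcal Bm^\top\approx I-C^{-1}\Big(I+\frac\lambda amm^\top\Big)=\lambda C^{-1}\Sigma,
\]
so \eqref{eq:pre2} yields \eqref{eq:T2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Fix a ray $\{(s\lambda,s\eta):s>0\}$. By Helly's theorem, every subsequence has a further subsequence along which the monotone functions $\mathsf E_N$ converge pointwise. Along it, all but countably many points of the ray are regular, and part (i) applies. The left-hand sides of \eqref{eq:T1} and \eqref{eq:T2} are bounded on compact sets of parameters. Dominated convergence, first along each ray and then over the rays, completes the proof.
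\end{proof}

\end{document}
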